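\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\title{Counting Hamilton cycles in regular graphs\\ with a small spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every $(n,d,\lambda)$-graph with $d-\lambda\ge(\log d)^{501}$ has $n!\left(\frac dn\right)^n(1+o(1))^n$ Hamilton cycles, where the $o(1)$ term tends to zero as $d\to\infty$, uniformly in $n$. Krivelevich obtained this formula assuming $d/\lambda\ge(\log n)^{1+\eps}$ and $\log d\cdot\log\frac d\lambda\gg\log n$. Our condition is best possible up to a factor polylogarithmic in $d$, even for the existence of one Hamilton cycle.
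\end{abstract}

\section{Introduction}

How much pseudo-randomness forces a regular graph to have as many Hamilton cycles as a random graph of the same density? We show that very little is needed, and that the amount does not depend on the number of vertices.

Write $h(G)$ for the number of Hamilton cycles in $G$. Its expectation in $G(n,d/n)$ is $\frac{(n-1)!}{2}(d/n)^n$, so the natural target for a $d$-regular graph on $n$ vertices is
\begin{equation}\label{target}
h(G)=n!\left(\frac dn\right)^n(1+o(1))^n=\left(\frac de\right)^n(1+o(1))^n .
\end{equation}
Estimates of this form were proved by Frieze \cite{Fr} for dense pseudo-random graphs, and by Cuckler and Kahn \cite{CK} for all regular graphs with $d\ge n/2$. For sparse graphs the standard model is the following.

\begin{defin}
An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues $d=\lambda_1\ge\dots\ge\lambda_n$ satisfy $|\lambda_i|\le\lambda$ for all $i\ge2$.
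\end{defin}

Krivelevich \cite{Kr} proved (\ref{target}) for $(n,d,\lambda)$-graphs with $d/\lambda\ge(\log n)^{1+\eps}$ and $\log d\cdot\log\frac d\lambda\gg\log n$. He asked for an extension to degrees polylogarithmic in $n$. Lower bounds of the form $(cd)^n$ for a class of pseudo-random graphs also appear in recent work of Aigner-Horev, Hefetz and Person \cite{AHP}.

More is known about the existence of a single Hamilton cycle. Following \cite{KS,GMS}, Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved that $d/\lambda\ge C$ suffices, for a large constant $C$; see also \cite{FHMV}. Brada\v c and Janzer \cite{BJ} allowed $\lambda\le(1-\delta)d$ with $\delta$ small, provided that $d\ge(\delta^{-1}\log n)^{10^9}$. M\"uyesser \cite{Mu} relaxed this to $d\ge C\delta^{-6}\log^3n$, which asks for a gap $d-\lambda$ of order $d^{5/6}\sqrt{\log n}$. A folklore conjecture recorded in \cite{Mu} says that $d\ge d_0(\delta)$ should be enough.

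Our main result is as follows.

\begin{thm}\label{main}
There is a constant $d_0$ such that every $(n,d,\lambda)$-graph $G$ with $d\ge d_0$ and
\begin{equation}\label{gap}
d-\lambda\ge(\log d)^{501}
\end{equation}
satisfies
\[
h(G)=n!\left(\frac dn\right)^n\exp\left\{O\left(\frac{n}{(d-\lambda)^{1/100}}\right)\right\},
\]
where the implicit constant is absolute.
\end{thm}

Thus (\ref{target}) holds however slowly $d$ tends to infinity, and the ratio $d/\lambda$ may be as small as $1+d^{-1+o(1)}$. Already the consequence $h(G)>0$ goes beyond the spectral results quoted above: it proves the folklore conjecture with $d_0(\delta)=\delta^{-1}(\log\delta^{-1})^{O(1)}$ as $\delta\to0$. There are non-Hamiltonian graphs of arbitrarily large degree with $d-\lambda\ge1/3$ (Section \ref{conc}), so (\ref{gap}) is optimal up to the polylogarithmic factor. We do not decide whether that factor can be removed, and we have not optimized the exponents.

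The proof finds a subgraph that can close a system of paths into one cycle, and covers the remaining vertices by perfect matchings between random layers. This plan is that of \cite{Mu}, and has its roots in \cite{HMMP,FHMV,DMMPS}. The main new ingredient is a closing subgraph with $n/(\log d)^{O(1)}$ terminals at the smallest permitted gap. We construct it so that its removal does not unbalance even very sparse cuts.

Section \ref{notation} fixes the notation and Section \ref{tools} develops the tools. The theorem is proved in Section \ref{proof}, and Section \ref{conc} discusses its sharpness.

\section{Definitions and notation}\label{notation}

Throughout, $G=(V,E)$ is as in Theorem \ref{main}, $d$ is sufficiently large, $N(v)$ is the neighborhood of $v$ in $G$, and $\bar S=V\setminus S$. Implicit constants are absolute, and $\log$ is the natural logarithm. We write $x=y\pm z$ for $|x-y|\le z$, and $f(S)=\sum_{v\in S}f(v)$.

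For a graph $F$, let $e_F(S,T)$ count the ordered pairs $(u,v)\in S\times T$ with $uv\in E(F)$, and put $e=e_G$. Let $\partial_F(S)$ count the edges of $F$ with exactly one end in $S$.

A \emph{cut} is a pair $(S,T)$ of subsets of $V$. The cuts $(\emptyset,\emptyset)$ and $(V,V)$ are \emph{trivial}. For $F\subseteq G$ and $P,Q\subseteq V$ put
\begin{gather*}
\partial_F(S,T)=e_F(S,\bar T)+e_F(\bar S,T),\qquad k(S,T)=\partial_G(S,T)/d,\qquad k(S)=k(S,S),\\
\partial_{P,Q}(S,T)=e(P\cap S,Q\setminus T)+e(P\setminus S,Q\cap T).
\end{gather*}
Thus $\partial_F(S,T)$ is the number of edges leaving $(S\times\{0\})\cup(T\times\{1\})$ in the bipartite double cover of $F$, and $\partial_F(S,S)=2\partial_F(S)$. We write just $k$ when the cut is clear. By regularity,
\begin{equation}\label{flux}
d(|S|-|T|)=e(S,\bar T)-e(\bar S,T),\qquad\text{and so}\qquad \big||S|-|T|\big|\le k(S,T).
\end{equation}

\section{Tools}\label{tools}

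\subsection{The spectral gap and some known results}

The second largest eigenvalue of the double cover of $G$ is at most $\lambda$. Hence, with $s=|S|+|T|$, we have $\partial_G(S,T)\ge(d-\lambda)s(2n-s)/(2n)$; see \cite[Chapter 9]{AS}. Let $L$ be the largest power of two with $2L^{500}\le d-\lambda$. Then $L\ge\log d$, $d\ge L^{500}$, and
\begin{equation}\label{exp}
d\,k(S,T)\ge L^{500}\min\{|S|+|T|,\ |\bar S|+|\bar T|\}\qquad\text{for every cut }(S,T).
\end{equation}
We make no further use of eigenvalues. Fix
\[
\eps=L^{-50},\qquad \kappa=L^{-350}.
\]

\begin{lem}[Bregman \cite{Bre}; Egorychev \cite{Eg}, Falikman \cite{Fa}]\label{per}
An $s\times s$ zero-one matrix with $d$ ones in each row has permanent at most $(d!)^{s/d}$. An $s\times s$ doubly stochastic matrix has permanent at least $s!/s^s\ge e^{-s}$.
\end{lem}

\begin{lem}[Pyber, R\"odl and Szemer\'edi \cite{PRS}]\label{prs}
For every $r$ there is $C_r$ such that, for $\Delta\ge2$, every graph of maximum degree at most $\Delta$ and average degree at least $C_r\log\Delta$ has an $r$-regular subgraph.
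\end{lem}

Next is the theorem of Marcus, Spielman and Srivastava \cite{MSS}. Its form for arbitrary rank was announced by Cohen and is proved in \cite[Theorem 6.1]{Bra} and \cite[Theorem 2.1]{Bo}.

\begin{lem}\label{mss}
Let $B_1,\dots,B_m$ be independent random positive semidefinite matrices taking finitely many values. If $\sum_i\E B_i\preceq \mathrm{Id}$ and $\E\tr B_i\le\tau$ for all $i$, then $\|\sum_iB_i\|\le(1+\sqrt\tau)^2$ with positive probability.
\end{lem}

We also use two elementary facts repeatedly.
\begin{itemize}
\item[(F)] If $\sigma:V(F)\to\mathbb R$ satisfies $|\sigma(X)|\le\theta\,\partial_F(X)$ for all $X\subseteq V(F)$, then $F$ carries a flow with net outflow $\sigma(v)$ at each $v$ and with at most $\theta$ on each edge. This follows from the max-flow min-cut theorem.
\item[(T)] List the vertices of a connected graph $F$ in depth-first order along a spanning tree. In this list, and in any sublist, a set $S$ separates at most $2\partial_F(S)$ pairs of consecutive vertices.
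\end{itemize}

\subsection{Routers and gates}

The first definition below is the Hamilton router of Bowtell, Montgomery, M\"uyesser and Pokrovskiy; see \cite[Section 4]{Mu}.

\begin{defin}
A \emph{router of order $m$} is a graph $R$ with disjoint $m$-sets $R^+$ of \emph{out-ports} and $R^-$ of \emph{in-ports}, with the following property. For every perfect matching $\pi$ of new edges between $R^+$ and $R^-$, the multigraph $R\cup\pi$ has a Hamilton cycle containing $\pi$.
\end{defin}

An edge is a router of order one. We may \emph{prolong} a port by a path of new vertices, whose last vertex then replaces it as a port. If $m\ge2$, joining an out-port to an in-port by a path of new vertices gives a router of order $m-1$. To increase the order we use gates.

\begin{defin}
A \emph{gate} $(\Gamma,X_0)$ consists of a bipartite graph $\Gamma$ with sides $X,Y$ and a set $X_0\subseteq X$ of vertices with pairwise disjoint neighborhoods. We require that $\Gamma$ has a perfect matching after any deletion of at most one edge at each vertex of $X_0$.
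\end{defin}

An even cycle with $|X_0|=1$ is a gate. The property is preserved by shrinking $X_0$, by taking disjoint unions, and by replacing edges with paths of odd length.

\begin{lem}\label{attach}
Let $R$ be a router and $(\Gamma,X_0)$ a gate with $V(R)\cap V(\Gamma)=X\setminus X_0\subseteq R^+$. Then $R\cup\Gamma$ is a router with out-ports $(R^+\setminus X)\cup Y$ and in-ports $R^-\cup X_0$.
\end{lem}

\begin{proof}
Let $\pi$ match the new out-ports to the new in-ports. Form a digraph on $X_0$ with an arc $x\to x'$ whenever $\pi$ matches $x'$ to a neighbor $y$ of $x$ in $\Gamma$. All in-degrees are at most one, so its directed cycles, including loops, are vertex disjoint. Choose one arc on each, and delete the corresponding edge $xy$ from $\Gamma$. A perfect matching $M$ remains.

Orient $M$ from $X$ to $Y$, and $\pi$ from out-ports to in-ports. By our deletions, $M\cup\pi$ has no directed cycle. It therefore consists of disjoint paths from $R^+$ to $R^-$ whose interiors partition $X_0\cup Y$. Apply the router property of $R$ to the matching defined by these paths, and substitute the paths for its edges.
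\end{proof}

As in \cite{HMMP,Mu}, any even cycle can be made to act as a $4$-cycle. Label it $x,a_1,\dots,a_s,x',b_s,\dots,b_1$, and join $a_i$ to $b_i$ by disjoint new paths for $2\le i\le s$. Call the result a \emph{ladder}. Its vertices are partitioned by the edge $xa_1$ and the zigzag path through $b_1,b_2,a_2,a_3,b_3,\dots,x'$. The same holds with the letters $a,b$ exchanged. Hence a ladder can replace the gate $(xa_1x'b_1,\{x\})$ in Lemma \ref{attach}, and attaching it takes only one out-port.

The next lemma provides gates in which $X_0$ is large and is present everywhere.

\begin{lem}\label{gate}
There is $c>0$ such that every $400$-regular bipartite graph $\Gamma$ with sides $X,Y$ has a set $X_0\subseteq X$ for which $(\Gamma,X_0)$ is a gate and
\[
|X_0\cap S|\ge c|S|-O(\partial_\Gamma(S))\qquad\text{for all }S\subseteq V(\Gamma).
\]
\end{lem}

\begin{proof}
Put $K=400$. Let $\Lambda$ be the Laplacian of $\Gamma$, let $\Lambda^+$ be its pseudoinverse, and let $P=\mathrm{Id}-\Lambda/K$. For $x\in X$ and $y\sim x$ define
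\[
v_{xy}=P(\one_x-\one_y),\qquad B_x=\sum_{y\sim x}(\Lambda^+)^{1/2}v_{xy}v_{xy}^{\sf T}(\Lambda^+)^{1/2}.
\]
The vectors $v_{xy}$ lie in the range of $\Lambda$, and $\sum_xB_x\preceq P^2\preceq\mathrm{Id}$. Call $x$ \emph{light} if $\tr B_x\le1/100$.

Fix $S$. Let $\Lambda_S$ be the Laplacian of $\Gamma[S]$, and put $P_S=\mathrm{Id}-\Lambda_S/K$. Call a vertex \emph{deep} if its ball of radius two lies in $S$. All but $O(\partial_\Gamma(S))$ vertices of $S$ are deep. For deep $x$ we have $v_{xy}=P_S(\one_x-\one_y)$. The formula $v^{\sf T}\Lambda^+v=\max_f(2\langle v,f\rangle-f^{\sf T}\Lambda f)$ then gives $v_{xy}^{\sf T}\Lambda^+v_{xy}\le v_{xy}^{\sf T}\Lambda_S^+v_{xy}$. Therefore
\[
\sum_{x\in X\text{ deep}}\tr B_x\le\tr(\Lambda_S^+P_S\Lambda_SP_S)\le\tr P_S^2\le |S|/K+\partial_\Gamma(S).
\]
Since $|X\cap S|\ge|S|/2-\partial_\Gamma(S)$, the set $S$ contains at least $|S|/4-O(\partial_\Gamma(S))$ light vertices. In particular, each component contains at least $200$.

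List the light vertices of each component as in (T), and divide the list into consecutive groups of between $100$ and $200$ vertices. Choose a uniformly random vertex $x$ from each group, and apply Lemma \ref{mss} to the matrices $100B_x$. We obtain a transversal $X_1$ of the groups with $\|\sum_{x\in X_1}B_x\|\le1/25$. That is,
\begin{equation}\label{thinstars}
\sum_{x\in X_1}\sum_{y\sim x}\langle v_{xy},f\rangle^2\le\tfrac1{25}f^{\sf T}\Lambda f\qquad\text{for all }f.
\end{equation}
By (T), $|X_1\cap S|\ge|S|/800-O(\partial_\Gamma(S))$ for every $S$. Let $X_0$ be a maximal subset of $X_1$ with pairwise disjoint neighborhoods. Every deep vertex of $X_1\cap S$ is within distance two of $X_0\cap S$, which gives the required lower bound.

Suppose that a permitted deletion destroys all perfect matchings. By Hall's theorem there are $S\subseteq X$ and $T\subseteq Y$ with $|S|>|T|$ such that all $t$ edges from $S$ to $Y\setminus T$ were deleted. By regularity, fewer than $t$ edges join $X\setminus S$ to $T$. So $f=\one_{S\cup T}$ satisfies $f^{\sf T}\Lambda f<2t$.

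Consider one of these $t$ edges, $xy$. All other neighbors of $x$ lie in $T$, as only one edge was deleted at $x$. No other neighbor of $y$ lies in $S$, as $y$ has only one neighbor in $X_0$. Thus $\langle v_{xy},f\rangle=1-2/K$, and (\ref{thinstars}) gives $t(1-2/K)^2<2t/25$, a contradiction.
\end{proof}

We also need gates of much smaller size than the host graph.

\begin{lem}\label{smallgate}
There is a constant $K\ge3$ with the following property. For every odd $r\ge5$, every $K$-regular bipartite graph on $N$ vertices contains a nonempty gate $(\Gamma,X_0)$ with
\[
|V(\Gamma)|\le\max\{2r,N2^{-r}\}\qquad\text{and}\qquad|X_0|=\Omega(|V(\Gamma)|/r).
\]
\end{lem}

\begin{proof}
Take $K$ large. A cycle of length at most $2r$ will do, so assume that the girth exceeds $2r$. Then $N\ge(K-1)^r$. Choose a uniformly random set of $s=\lfloor N(K-1)^{1-r}/10\rfloor$ \emph{roots}, and put $\rho=s/N$. Note that $1/20\le\rho(K-1)^{r-1}\le1/10$. A path of length $r$ is \emph{rooted} if both ends are roots. A rooted path is \emph{clean} if its interior contains no root and meets no other rooted path.

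Condition on a given path being rooted. By the girth assumption, another path of length $r$ that shares an end with it and meets its interior also shares the edge at that end, and does not share the other end. So the conditional probability that the given path is not clean is at most
\[
r\rho+2(K-1)^{r-1}\rho+r^2K(K-1)^{r-1}\rho^2\le1/2.
\]
There are $NK(K-1)^{r-1}/2$ paths of length $r$, each rooted with probability at least $\rho^2/2$. Hence some outcome has at least $Ks/160$ clean paths.

These paths subdivide a simple bipartite graph on the roots, of maximum degree at most $K$ and average degree at least $K/80$. By Lemma \ref{prs} it has a $400$-regular subgraph, say on $s'$ vertices. By Lemma \ref{gate} this subgraph is a gate with $|X_0|\ge cs'$. Its subdivision is a gate on at most $200rs'\le N2^{-r}$ vertices.
\end{proof}

\subsection{Smooth cuts}

Under (\ref{exp}) there are too many cuts for a union bound. In the spirit of Sapozhenko's container method \cite{Sa}, we approximate them by cuts with short descriptions. For $Z\subseteq V$ put
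\[
\langle Z\rangle=\{v\in V:|N(v)\cap Z|\ge L^2\}.
\]

\begin{defin}
A cut $(S,T)$ is \emph{smooth} if $(S,T)$ or $(\bar S,\bar T)$ equals $(\langle Z_1\rangle,\langle Z_2\rangle)$ for some sets with $1\le|Z_1|+|Z_2|\le\kappa\,k(S,T)$. A set $S$ is smooth if $(S,S)$ is.

For $\eps\le p\le1$, two sets $P,Q\subseteq V$ form a \emph{$p$-pair} if every vertex of either set has $(1\pm0.1)pd$ neighbors in the other, and $\partial_{P,Q}(S,T)\ge p^2d\,k(S,T)/2$ for every smooth cut.
\end{defin}

If $(S,T)$ is smooth, so are $(T,S)$ and $(\bar S,\bar T)$. Every smooth cut has $k\ge1/\kappa$, which will absorb errors caused by a few vertices.

\begin{lem}\label{approx}
Let $(P,Q)$ be a $p$-pair, let $X\subseteq P$ and $Y\subseteq Q$, and put $w=\partial_{P,Q}(X,Y)/(pd)$. There is a smooth or trivial cut $(S,T)$ with
\[
|X\triangle(S\cap P)|+|Y\triangle(T\cap Q)|+p\,k(S,T)=O(w).
\]
If $P=Q$ and $X=Y$, we can take $S=T$.
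\end{lem}

\begin{proof}
We count the vertices of $P$ and of $Q$ separately, even if the sets overlap. Passing to complements, assume that $x=|X|+|Y|\le(|P|+|Q|)/2$. If $x\le100w$, take $S=T=\emptyset$. So let $x>100w$.

Call a vertex \emph{stable} if it lies on fewer than $pd/4$ of the edges counted by $\partial_{P,Q}(X,Y)$. At most $8w$ vertices are unstable. Choose $Z_1\subseteq Y$ and $Z_2\subseteq X$ by keeping each vertex independently with probability $\rho=2L^2/(pd)$, taking $Z_1=Z_2$ if $X=Y$. Put $S=\langle Z_1\rangle$ and $T=\langle Z_2\rangle$.

A stable vertex of $X$ has at least $1.3L^2$ neighbors in $Z_1$ in expectation, and a stable vertex of $P\setminus X$ has at most $0.5L^2$. The same holds on the other side. By Chernoff's bound, a stable vertex is misclassified by $(S,T)$ with probability at most $d^{-3}$. At most $(d+1)x$ vertices can be misclassified at all. So some outcome has $|Z_1|+|Z_2|\le2\rho x$ and
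\[
\Delta:=|X\triangle(S\cap P)|+|Y\triangle(T\cap Q)|\le8w+x/d\le x/2.
\]
Both $|S|+|T|$ and $|\bar S|+|\bar T|$ are then at least $x/2$, so $x/d\le2L^{-500}k$ by (\ref{exp}). This gives $1\le|Z_1|+|Z_2|\le\kappa k$, and the cut is smooth. Finally,
\[
p^2dk/2\le\partial_{P,Q}(S,T)\le pdw+1.1pd\Delta,
\]
so $pk\le20w+5L^{-500}k$. Hence $pk=O(w)$, and also $\Delta=O(w)$.
\end{proof}

It follows that fractional matchings can be certified on smooth cuts alone.

\begin{lem}\label{match}
Let $\eps\le p\le1$ and $\eta\le0.1$. Let $P,Q\subseteq V$ be disjoint, and let $t:P\cup Q\to[1-\eta,1+\eta]$ satisfy $t(P)=t(Q)$. Suppose that all degrees in the bipartite graph $G[P,Q]$ are $(1\pm\eta)pd$, and that for every smooth cut
\[
e(P\cap S,Q\setminus T)=p^2e(S,\bar T)\pm\eta p^2dk,\qquad t(P\cap S)-t(Q\cap T)=p(|S|-|T|)\pm\eta pk.
\]
Then the edges of $G[P,Q]$ have weights $(1\pm O(\eta))/(pd)$ that sum to $t(v)$ at every vertex $v$.
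\end{lem}

\begin{proof}
The hypotheses for $(S,T)$ and $(\bar S,\bar T)$ show that $(P,Q)$ is a $p$-pair. Give each edge weight $1/(pd)$, and let $\sigma(v)$ be the weight at $v$ minus $t(v)$. Then $|\sigma(v)|\le2\eta$ and $\sigma(P)=\sigma(Q)$. For a smooth cut, (\ref{flux}) gives
\[
\sigma(P\cap S)-\sigma(Q\cap T)=\frac{e(P\cap S,Q\setminus T)-e(P\setminus S,Q\cap T)}{pd}-t(P\cap S)+t(Q\cap T)=O(\eta pk).
\]
By Lemma \ref{approx}, $|\sigma(X)-\sigma(Y)|=O(\eta)\partial_{P,Q}(X,Y)/(pd)$ for all $X\subseteq P$ and $Y\subseteq Q$. Apply (F) to the function equal to $\sigma$ on $P$ and to $-\sigma$ on $Q$. Subtract from the weight of each edge its flow from $P$ to $Q$.
\end{proof}

\subsection{Sampling edges and vertices}

We use the Local Lemma to control all smooth cuts at once, with no loss depending on $n$.

A \emph{code} is a quadruple $z=(Z_1,\dots,Z_4)$ of subsets of $V$. Its \emph{support} is their union, and $|z|$ is the size of the support. Fix finitely many independent random variables. A \emph{term} is a function $Y(z)\in[-1,1]$ of the code and of at most two specified variables, which it \emph{reads}. Each term has a \emph{scope} in $V$: it depends on the sets $Z_i$ only through their intersections with the scope, and it vanishes if these are all empty.

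A \emph{statistic of overlap $r$} is a sum of terms in which each variable is read at most $r$ times. A family of statistics is \emph{local} if each scope has at most $d^{10}$ vertices and, over the whole family, each vertex lies in the scope of at most $d^{10}$ terms and each variable is read by at most $d^{10}$ terms.

\begin{lem}\label{lll}
Fix a local family and $0<\delta\le1$. With probability at least $e^{-n/d}$, every statistic $\sum Y$ in the family, of overlap $r$ say, satisfies
\[
\Big|\sum Y(z)-\sum\E Y(z)\Big|\le\delta\sum\E|Y(z)|+100rL|z|/\delta\qquad\text{for every code }z.
\]
\end{lem}

\begin{proof}
Fix a statistic and a code. Finner's form of H\"older's inequality \cite{Fi} says that $\E\prod f_i\le\prod(\E f_i^r)^{1/r}$ for nonnegative functions $f_i$ of independent variables, each variable being read at most $r$ times. With $e^x\le1+x+x^2$ for $|x|\le1$, it gives
\[
\E\exp\Big(\pm\frac\delta r\sum Y\Big)\le\exp\Big(\frac1r\sum\big(\pm\delta\E Y+\delta^2\E|Y|\big)\Big).
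\]
By Markov's inequality, the estimate fails with probability at most $2d^{-100|z|}$.

Join two vertices if they lie in the scopes of two terms that coincide or read a common variable. This auxiliary graph has maximum degree less than $d^{31}$. Each scope meets at most one component of the support of a code. By additivity, it suffices to treat codes with nonempty connected support.

For such a code $z$, the event that some statistic fails has probability at most $2|z|d^{10-100|z|}\le d^{-80|z|}$. It is mutually independent of the events whose supports are at distance at least two from that of $z$. At most $(15ed^{31})^s\le d^{32s}$ connected codes of size $s$ contain a given vertex. So the weights $x_z=d^{-70|z|}$ sum to at most $2d^{-38}$ at each vertex, and satisfy the condition of the general Local Lemma \cite[Lemma 5.1.1]{AS}. No event occurs with probability at least $\prod_z(1-x_z)\ge e^{-n/d}$.
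\end{proof}

Below, each term is attached to an edge or to a block of fewer than $d$ vertices, and its scope lies within distance one of that edge or block. The resulting families are all local.

\begin{lem}\label{edges}
For every $H\subseteq G$ and $0<\rho\le1$ there is a spanning subgraph $F$ of $H$ such that:
\begin{enumerate}
\item[(a)] $\deg_F(v)=(1\pm0.1)\rho\deg_H(v)\pm O(L)$ for every vertex $v$;
\item[(b)] $\partial_F(S,T)\le2\rho\,\partial_H(S,T)+\eps k$ for every smooth cut;
\item[(c)] if $H=G[W]$, where $(W,W)$ is a $p$-pair and $\rho=L^2/(pd)$, then $\partial_F(X,Y)\ge\rho\,\partial_H(X,Y)/2$ for all $X,Y\subseteq W$.
\end{enumerate}
\end{lem}

\begin{proof}
Keep each edge independently with probability $\rho$. Apply Lemma \ref{lll} with $\delta=0.1$ to the statistics $\one[v\in Z_1]\deg_F(v)$, one for each $v$, and to
\[
\partial_F(\langle Z_1\rangle\triangle Z_3,\ \langle Z_2\rangle\triangle Z_4).
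\]
Written as sums over ordered edges, they have overlap at most two. Since $\partial_F$ is unchanged when both sets are complemented, (a) and (b) follow. For (c), Lemma \ref{approx} shows that $(X,Y)$ or its complement is described on $W$ by a code of size $O(w)$. The expectation of $\partial_F(X,Y)$ is $L^2w$, and the deviation is at most $0.1L^2w+O(Lw)$.
\end{proof}

Apply this lemma to the $1$-pair $(V,V)$. By (c) and (\ref{exp}), the double cover of $F$ is connected. List one of its sides as in (T). By (b), we get a linear order on $V$ such that
\begin{equation}\label{order}
\text{for every smooth cut $(S,T)$, the set $S$ separates $O(L^2k)$ consecutive pairs.}
\end{equation}
We sample vertices within short blocks of this order, because independent sampling would leave imbalances too large for the sparse cuts to correct.

A \emph{hierarchy of depth $J$} on $V'\subseteq V$ is obtained as follows. The set $V'$ is the \emph{class of density $1$}. Every class of density $p>2^{-J}$ is split into an ordered pair of \emph{halves}, whose sizes differ by at most one. These are the classes of density $p/2$. A class of density $p$ has $\lfloor p|V'|\rfloor$ or $\lceil p|V'|\rceil$ vertices.

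\begin{lem}\label{hier}
Suppose that $2^J\le\kappa d$ and that every $v\in V$ has at least $d/2$ neighbors in $V'$. Then at least $2^{J|V'|}e^{-\eps n}$ hierarchies of depth $J$ on $V'$ satisfy the following, for all classes $P,Q$ of a common density $p$ (possibly $P=Q$), all $v\in V$ and all smooth cuts:
\begin{enumerate}
\item[(a)] $|N(v)\cap P|=(1\pm\eps)p|N(v)\cap V'|$;
\item[(b)] $|S\cap P|=p|S\cap V'|\pm\eps k$;
\item[(c)] $e(S\cap P,\bar T)=p\,e(S\cap V',\bar T)\pm\eps dk$;
\item[(d)] $e(S\cap P,\bar T\cap Q)=p^2e(S\cap V',\bar T\cap V')\pm\eps pdk$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\beta=\eps/L^3$ and $b=1/\beta$, so that $\kappa\le\beta^6$. Suppose that the classes of density $p$ have been constructed and satisfy (a)--(d). Divide each, in the order (\ref{order}), into consecutive blocks of size $b$ and at most one shorter block. Independently for each block, choose a uniformly random ordered split into two parts whose sizes differ by at most one. This defines the halves.

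Let $P',Q'$ be halves of $P,Q$. We apply Lemma \ref{lll} with $\delta=\beta^3$ to four kinds of statistics. Those that involve a cut are included both for $(\langle Z_1\rangle,\langle Z_2\rangle)$ and for its complement.

For (a), the statistic $\one[v\in Z_1]\,|N(v)\cap P'|$ has overlap $b$. Since $pd\ge\beta^{-6}$,
\[
|N(v)\cap P'|=\tfrac12|N(v)\cap P|\pm O(\beta pd).
\]

For (b), use the term $(|S\cap B\cap P'|-|S\cap B|/2)/b$ for each full block $B\subseteq P$. It has mean zero, and it vanishes unless $S$ splits $B$. By (\ref{order}), only $O(L^2k)$ blocks are split. Allowing for the short block,
\[
\big||S\cap P'|-\tfrac12|S\cap P|\big|=O(b\delta L^2k+bL\kappa k/\delta+b)=O(\beta k).
\]

For (c), a sum over ordered edges has overlap $bd$, and gives
\[
e(S\cap P',\bar T)=\tfrac12e(S\cap P,\bar T)\pm O(\beta dk).
\]

For (d), the sum over ordered edges from $P$ to $Q$ has overlap $4bpd$ by (a), and expectation at most $2pdk$ by (d). Each edge goes from $P'$ to $Q'$ with probability $1/4$, unless its ends share a block. By (b) and (\ref{exp}), the number of such exceptional edges from $S$ to $\bar T$ is at most
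\[
b\min\{|S\cap P|,|\bar T\cap P|\}\le b(L^{-500}pdk+\eps k)\le\beta pdk.
\]
Hence $e(S\cap P',\bar T\cap Q')=\frac14e(S\cap P,\bar T\cap Q)\pm O(\beta pdk)$.

There are at most $2L$ rounds, and $L\beta=\eps/L^2$. So the accumulated errors stay within (a)--(d).

In each round there are at most $\beta n+2^J\le2\beta n$ blocks, and so at least $2^{|V'|}(b+1)^{-2\beta n}$ equally likely outcomes. A fraction at least $e^{-n/d}$ of them succeed. In total we get at least $2^{J|V'|}e^{-O(\beta L^2n)}\ge2^{J|V'|}e^{-\eps n}$ hierarchies.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

By Stirling's formula, it is enough to prove that $h(G)=(d/e)^ne^{O(n/L^5)}$. As in \cite{Kr}, the upper bound holds because $h(G)$ is at most the permanent of the adjacency matrix. Lemma \ref{per} gives
\[
h(G)\le(d!)^{n/d}=(d/e)^ne^{O(n\log d/d)}.
\]
The lower bound takes four steps.
\begin{enumerate}
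\item We set aside sparse reservoirs, through which evenly distributed sets can be linked.
\item We grow a router inside a very sparse class, all of whose subsets are evenly distributed.
\item We enlarge it to order about $n/L^{18}$, using Lemma \ref{gate} to keep the ports evenly distributed.
\item We split the remaining vertices into layers, and count the perfect matchings between consecutive layers. The router turns each choice into a Hamilton cycle.
\end{enumerate}

\subsection{Reservoirs}

Fix a hierarchy on $V$ given by Lemma \ref{hier}, with $J$ as large as permitted. Choose a class $U_0$ of density $L^{-6}$. Inside $U_0$ choose $2L^3$ classes of density $q=L^{-10}$, called \emph{reservoirs}, and a class $A$ of density $a=L^{-16}$ disjoint from them. Inside $A$ choose disjoint classes $A^+,A^-,A_0$. The first two have density $L^{-18}$, and the density of $A_0$ lies between $L^{355}/d$ and $2L^{355}/d$.

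By Lemma \ref{hier}, $(A,A)$ is an $a$-pair and $(W,W)$ is a $q$-pair for each reservoir $W$. Use Lemma \ref{edges} to choose the following graphs:
\begin{itemize}
\item $F_A\subseteq G[A]$ with $\rho=L^2/(ad)$;
\item for each reservoir $W$, $F_W\subseteq G[W]$ with $\rho=L^2/(qd)$, and $F'_W\subseteq G[A,W]$ with $\rho=L^2/(ad)$;
\item for each class $C\subsetneq A$ of density $p$ that has halves $C',C''$, $F_C\subseteq G[C',C'']$ with $\rho=2L^2/(pd)$.
\end{itemize}
All degrees in these graphs are $(1\pm0.2)L^2$, except that vertices of $A$ have degree $(1\pm0.2)L^8$ in $F'_W$. The graph $F_A$ is connected, by Lemmas \ref{approx} and \ref{edges}(c). For every smooth cut, Lemmas \ref{hier}(d) and \ref{edges}(b) give
\begin{equation}\label{thin}
\partial_{F_W}(S,T),\ \partial_{F'_W}(S,T)=O(L^{-8}k),\qquad \partial_{F_A}(S,T),\ \partial_{F_C}(S,T)=O(L^{-14}k).
\end{equation}
For $F'_W$ we have split $W$ into $L^6$ classes of density $a$.

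For $Q\subseteq A$, let $\disc(Q)$ be the least $\theta\ge0$ such that $|Q\cap S|=|Q||S|/n\pm\theta k(S)$ for all smooth sets $S$. It is subadditive under disjoint unions and under removal of a subset. By Lemma \ref{hier}(b), every class in $A$ has discrepancy at most $2\eps$. So does every subset of $A_0$. Indeed, it suffices to consider $|S|\le n/2$, and then (\ref{exp}) gives
\begin{equation}\label{azero}
|S|\le L^{-500}dk,\qquad |A_0||S|/n\le\eps k,\qquad |A_0\cap S|\le2\eps k.
\end{equation}

To \emph{link} disjoint $m$-sets $P,Q\subseteq A$ \emph{through $W$} is to find $m$ vertex disjoint paths from $P$ to $Q$ in $F_W\cup F'_W$ with interiors in $W$. The pairing is not prescribed.

\begin{lem}\label{link}
Let $W$ be a reservoir.
\begin{enumerate}
\item[(i)] Any disjoint sets $P,Q\subseteq A$ of equal size and of discrepancy at most $L^{-11}$ can be linked through $W$.
\item[(ii)] For every $U\subseteq W$ with $|U|\le n/d^5$ there is a set of at most $n/d^3$ \emph{blocked} vertices of $A_0$ with the following property. Any two disjoint $m$-sets of unblocked vertices of $A_0$ can be linked through $W$, avoiding $U$ and using $O(d^2m\log(n/m))$ vertices.
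\end{enumerate}
\end{lem}

\begin{proof}
Write $\partial=\partial_{F_W}$. By Lemmas \ref{approx} and \ref{edges}(c), for each $X\subseteq W$ there is a set $S$, either smooth or equal to $\emptyset$ or $V$, with
\begin{equation}\label{resapprox}
|X\triangle(S\cap W)|+qk(S)=O(L^{-2}\partial(X)).
\end{equation}
For $v\in A$ let $\mu_v$ be the uniform probability measure on its neighbors in $F'_W$, and put $\mu_Q=\sum_{v\in Q}\mu_v$. Then $\mu_A\le2L^{-6}$ pointwise. For smooth $S$, (\ref{thin}) gives
\begin{equation}\label{mu}
\mu_Q(S)=|Q\cap S|\pm O(L^{-16}k).
\end{equation}

(i) The function $\sigma=\mu_P-\mu_Q$ has total zero, and $|\sigma(S)|=O(qk/L)$ for smooth $S$. By (\ref{resapprox}), $|\sigma(X)|=O(L^{-3}\partial(X))$ for all $X\subseteq W$. Combine the flow given by (F) with the flows $\mu_v$ on $F'_W$. The result has value $|P|$, and it passes one unit through each vertex of $P\cup Q$ and $O(1/L)<1$ through each vertex of $W$. Integrality of flows with unit vertex capacities gives the paths.

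(ii) Define $\nu=L^3\mu_{A_0}+1/d$ on $W$, so that $\nu\le1$ pointwise. By (\ref{azero}) and (\ref{mu}), $\nu(S\cap W)\le qk$ for smooth $S$ with $|S|\le n/2$. So (\ref{resapprox}) implies
\[
\partial(X)\ge\min\{\nu(X),\nu(W\setminus X)\}\qquad\text{for all }X\subseteq W.
\]

We first restore expansion after deleting $U$, by the usual pruning argument. Take a maximal set $D$ with $U\subseteq D\subseteq W$, $\nu(D)\le\frac23\nu(W)$ and $\partial(D)\le2L^2|U|+\nu(D)/4$; the set $U$ itself qualifies. Since $\partial(D)\ge\nu(D)/2$, we have $\nu(D)\le8L^2|U|\le\nu(W)/6$. Put $W'=W\setminus D$. By maximality,
\begin{equation}\label{pruned}
e_{F_W}(X,W'\setminus X)\ge\tfrac14\min\{\nu(X),\nu(W'\setminus X)\}\qquad\text{for all }X\subseteq W',
\end{equation}
as otherwise the lighter side could be added to $D$.

Block the vertices of $A_0$ with an $F'_W$-neighbor in $D$. There are at most $2L^2d\,\nu(D)\le n/d^3$ of them. If $P,Q$ are unblocked, then $\sigma=\mu_P-\mu_Q$ is supported on $W'$, has total zero, and satisfies $|\sigma|\le L^{-3}\nu$. By (\ref{pruned}), the argument of (i) links $P$ to $Q$ with interiors in $W'$.

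It remains to shorten the paths. Keep their sets of first and last vertices in $W'$, and choose $m$ disjoint paths between these sets in $F_W[W']$ of minimum total length. This is a minimum cost flow: each vertex $v$ is an arc $v^-v^+$ of capacity one and cost zero, and each edge $vw$ gives uncapacitated arcs $v^+w^-$ and $w^+v^-$ of cost one. By duality there is an integer potential $\phi$ such that:
\begin{itemize}
\item $\phi(v^+)\ge\phi(v^-)$ if $v$ is used, and $\phi(v^+)\le\phi(v^-)$ otherwise;
\item $\phi(w^-)\le\phi(v^+)+1$ for every arc $v^+w^-$, with equality if it is used.
\end{itemize}
Put $X_t=\{v\in W':\phi(v^-)\le t\}$ and $s_t=\min\{|X_t|,|W'\setminus X_t|\}$. Each path has at most one vertex in $X_{t+1}\setminus X_t$, and at most one vertex with $\phi(v^-)\le t<\phi(v^+)$. So all but at most $m$ vertices of $X_t$ have all their neighbors in $F_W[W']$ inside $X_{t+1}$. By (\ref{pruned}), whenever $s_t\ge d^2m$,
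\[
|X_{t+1}\setminus X_t|\ge\frac{s_t}{8L^2d}-m\ge\frac{s_t}{d^2}.
\]
There are therefore only $O(d^2\log(n/m))$ such values of $t$, each contributing at most $m$ vertices to the paths. The other values of $t$ contribute $O(d^2m)$ vertices in total.
\end{proof}

\subsection{A small router}

We construct a router with all ports in $A_0$ and of order between $m_1=|A_0|/L^3$ and $2m_1$, using the first $L^3$ reservoirs. Since $\log n\le L+\log(n/d)$, we have $m_1\ge L\log^3n$. Also $\log(n/m_1)\le L$.

The construction proceeds in moves. A reservoir is \emph{open} if at most $n/d^5$ of its vertices have been used. Lemma \ref{link}(ii), applied to its used vertices, then assigns it a blocked set. A vertex of $A_0$ is \emph{fresh} if it is unused and is not blocked for any open reservoir.

In a \emph{move} we pick some fresh vertices, possibly with edges of $F_{A_0}$ among them. We then make at most two linkages between vertices picked in this move or the previous one. They go through distinct open reservoirs that were not used in the previous move. The blocked sets of these reservoirs have not changed since the vertices were picked, so Lemma \ref{link}(ii) applies.

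Assume for now that suitable reservoirs exist, and that the fresh vertices always span a $K$-regular subgraph of $F_{A_0}$, with $K$ from Lemma \ref{smallgate}. We check both assumptions below. Start with a fresh edge, and let $m$ denote the order of the current router $R$.

\emph{While $m<100\log n$, attach ladders.} Pick a fresh cycle $x,a_1,\dots,a_s,x',b_s,\dots,b_1$ of length $O(\log n)$, and $m-1$ further fresh vertices. Link $R^+$ to these $m-1$ vertices together with $x'$. Regard the $m-1$ vertices and all $a_i,b_i$ as loose ends. For each $i=2,\dots,s$ make one move, which links the current end of $a_i$ to that of $b_i$ and prolongs all other loose ends to fresh vertices. This attaches a ladder and prolongs the out-ports, so the order increases by one. In all, this phase takes $O(\log^2n)$ moves, each with $O(\log n)$ paths.

\emph{Then, while $m<m_1$, attach small gates.} Let $r=O(\log(n/m))$ be the least odd integer with $n2^{-r}\le m/2$. Then $r\ge5$ and $2r\le m/2$. Use Lemma \ref{smallgate} to collect disjoint gates on fresh vertices until their union $(\Gamma,X_0)$ has between $m/2$ and $m$ vertices. Link $R^+$ to $X\setminus X_0$ together with the appropriate number of other fresh vertices, and apply Lemma \ref{attach}. This single move increases the order by $\Omega(m/\log(n/m))$, and by at most $m$. So doubling the order from $m$ takes $O(\log(n/m))$ moves.

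We now check the assumptions. The number of vertices of $A_0$ ever picked is $O(\log^3n+m_1L)=O(|A_0|/L^2)$, and at most $L^3n/d^3$ are blocked at any time. Hence the fresh vertices span a subgraph of $F_{A_0}$ of average degree at least $L^2/2$. It has a $K$-regular subgraph by Lemma \ref{prs}.

If $n<d^{20}$, there are only $O(L^2)$ moves, so there are always unused reservoirs. If $n\ge d^{20}$, then summing over dyadic ranges of $m$ shows that the moves with $m\le n/d^{10}$ use at most
\[
O(d^2\log^4n+nd^{-8}\log^2d)\le n/d^5
\]
reservoir vertices in total. There are $O(L^2)$ other moves, so all but $O(L^2)$ of the $L^3$ reservoirs stay open. This completes the construction.

\subsection{Enlarging the router}

From now on each linkage uses a new reservoir and Lemma \ref{link}(i). To meet its hypothesis we need to select sets of small discrepancy.

\begin{lem}\label{select}
Let $C\subsetneq A$ be a class that has halves. Suppose that $D\subseteq C$ satisfies $|D\cap S|\ge\alpha|S|-O(\partial_{F_C}(S))$ for all $S\subseteq C$. Then for every integer $0\le g\le\alpha|C|$, the set $D$ has a $g$-subset of discrepancy $O(L^{-14})$.
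\end{lem}

\begin{proof}
Give each vertex of $C$ a demand $g/|C|$, each vertex of $D$ a supply of at most one, and each edge of $F_C$ a large constant capacity. The hypothesis is the cut condition for meeting all demands. So there is $x:D\to[0,1]$ of total $g$ with
\[
x(S\cap D)=g|S\cap C|/|C|\pm O(\partial_{F_C}(S))\qquad\text{for all }S\subseteq V.
\]
List $D$ as in (T), applied to $F_A$. Select a vertex whenever the integer part of the partial sum of $x$ increases. The selected set $Q$ has size $g$, and $|Q\cap S|=x(S\cap D)\pm2\partial_{F_A}(S)$. Now use (\ref{thin}) and $\disc(C)\le2\eps$.
\end{proof}

Put $m^*=\min\{|A^+|,|A^-|\}$. Suppose that $R$ has order $m$ with $m_1\le m<m^*$, and that $\disc(R^+)\le L^{-11}$. This holds initially, since $R^+\subseteq A_0$. Choose disjoint unused classes $C,C^*\subseteq A\setminus(A^+\cup A^-\cup A_0)$ of densities $p$ and $8p$, where $m/4<pn\le m/2$. As $m\ge m_1$, we have $p\ge2/(\kappa d)$, so $C$ has halves $C',C''$.

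Let $\Gamma$ be the union of a maximal family of vertex disjoint $400$-regular subgraphs of $F_C$, with sides $X\subseteq C'$ and $Y\subseteq C''$. A set $S\subseteq C$ spans at least $0.4L^2|S|-\partial_{F_C}(S)$ edges of $F_C$. By Lemma \ref{prs}, only $O(|S|\log L)$ of them avoid $V(\Gamma)$. Hence $|S\cap V(\Gamma)|\ge|S|/4-\partial_{F_C}(S)$. Lemma \ref{gate} now gives a gate $(\Gamma,X_0)$ with
\[
|X_0\cap S|\ge c|S|/4-O(\partial_{F_C}(S))\qquad\text{for all }S\subseteq C.
\]
By Lemma \ref{select}, we may shrink $X_0$ to a set of size $g=\min\{\lfloor c|C|/4\rfloor,m^*-m\}$ and discrepancy $O(L^{-14})$. The same lemma, with $D=C^*$ and $\alpha=1$, gives $P\subseteq C^*$ of size $m-|C'|+g\le m$ and discrepancy $O(L^{-14})$.

Link $R^+$ to the $m$-set $(C'\setminus X_0)\cup P$, and attach the gate. We get a router of order $m+g$ with out-ports $(C'\setminus X)\cup Y\cup P$. A perfect matching of $\Gamma$ shows that $|X\cap S|=|Y\cap S|\pm\partial_{F_C}(S)$. So the new set of out-ports has discrepancy $O(L^{-14})$, regardless of the previous discrepancy. The discrepancy of the set of in-ports increases by $O(L^{-14})$.

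Every step except possibly the last multiplies the order by $1+\Omega(1)$, so we reach order $m^*$ in $O(L)$ steps. There are enough reservoirs for this. There are also enough unused classes, since $A$ contains $L^2/8$ classes of density $8L^{-18}\ge8p$. At the end $\disc(R^-)=O(L^{-13})$. Two further linkages prolong the out-ports to an $m^*$-subset of $A^+$ and the in-ports to an $m^*$-subset of $A^-$.

Put $\ell=L^{40}$. Join one out-port to one in-port by a path with between $\ell$ and $2\ell$ interior vertices, all outside $U_0$. Choose its length so that the number of vertices outside the router becomes divisible by $\ell$. Such a path can be found greedily, by Lemma \ref{hier}(a).

Call the final router $R$. Then $R^\pm\subseteq A^\pm$ and $|A^\pm\setminus R^\pm|\le2$. We used $O(L^3)$ reservoirs and $O(L)$ graphs $F_C$, so (\ref{thin}) gives
\begin{equation}\label{Rthin}
\partial_R(S,T)=O(L^{-5}k)\qquad\text{for every smooth cut.}
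\end{equation}

\subsection{Covering and counting}

Put $U=V(R)$, $V'=V\setminus U$ and $n'=|V'|=n-O(n/L^6)$. All but at most $2\ell$ vertices of $U$ lie in $U_0$. By Lemma \ref{hier}(a) and (c) for $U_0$, every vertex and every smooth cut satisfy
\begin{equation}\label{rest}
|N(v)\cap V'|=(1-O(L^{-5}))d,\qquad e(S\cap V',\bar T\cap V')=e(S,\bar T)\pm O(L^{-5}dk).
\end{equation}
We claim that also
\begin{equation}\label{balance}
|S\cap V'|-|T\cap V'|=|S|-|T|\pm O(L^{-5}k).
\end{equation}
By the router property, $U$ is partitioned into paths of $R$ whose ends are exactly the ports. Summing $\one_S(u)-\one_T(v)$ over both orientations $(u,v)$ of all their edges, we get
\[
2\big(|S\cap U|-|T\cap U|\big)=|S\cap(R^+\cup R^-)|-|T\cap(R^+\cup R^-)|\pm\partial_R(S,T).
\]
The port terms contribute $O(L^{-18}k)$, by Lemma \ref{hier}(b) and (\ref{flux}). So (\ref{balance}) follows from (\ref{Rthin}).

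Apply Lemma \ref{hier} again, now to $V'$ with $2^J=\ell$. It gives at least $\ell^{n'}e^{-\eps n}$ ordered partitions $V'=V_1\cup\dots\cup V_\ell$ into classes of density $1/\ell$, all of size $n'/\ell$. Fix one of them.

\emph{Consecutive layers.} By Lemma \ref{hier}, (\ref{rest}) and (\ref{balance}), each pair $(V_i,V_{i+1})$ satisfies the hypotheses of Lemma \ref{match} with $p=1/\ell$, $t=1$ and $\eta=O(L^{-5})$. So $G[V_i,V_{i+1}]$ supports a doubly stochastic matrix with entries at most $(1+O(L^{-5}))\ell/d$. By Lemma \ref{per}, its number of perfect matchings is at least
\begin{equation}\label{pm}
\left(\frac{d}{e\ell}\right)^{n'/\ell}e^{-O(L^{-5}n/\ell)}.
\end{equation}

\emph{The ports.} We find a perfect matching $M$ between $R^+\cup V_\ell$ and $R^-\cup V_1$ with no edge from $V_\ell$ to $V_1$. It suffices to find a fractional one. Let each vertex of $V_1$ spread weight one equally over its edges to $R^+$, and each vertex of $V_\ell$ over its edges to $R^-$. Let $y(v)$ be the weight received by a port $v$. Then $y(v)=O(L^{18}/\ell)=O(L^{-22})$ and $y(R^+)=y(R^-)$. For a smooth cut, Lemma \ref{hier}(c) gives
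\[
\big|y(R^+\cap S)-|V_1\cap T|\big|\le\frac{2L^{18}}d\big(e(V_1\cap T,\bar S)+e(V_1\cap\bar T,S)\big)=O(L^{-22}k).
\]
In the same way $y(R^-\cap T)=|V_\ell\cap S|\pm O(L^{-22}k)$. Moreover $|V_1\cap T|-|V_\ell\cap S|=O(k/\ell)$, by Lemma \ref{hier}(b), (\ref{balance}) and (\ref{flux}). Together with the properties of the classes $A^\pm$, these estimates show that Lemma \ref{match} applies to $(R^+,R^-)$ with $p=L^{-18}$, $t=1-y$ and $\eta=O(L^{-4})$. Its weights complete the fractional matching, so $M$ exists.

\emph{The count.} Choose any perfect matching between each two consecutive layers. Together with $M$, these matchings form disjoint paths that pair $R^+$ with $R^-$ and whose interiors partition $V'$. The router completes them to a Hamilton cycle of $G$.

This cycle determines both the partition and the chosen matchings. Indeed, its restriction to $V'$ consists of paths on $\ell$ vertices, and $V_i$ is the set of their $i$-th vertices, counted from the ends attached to $R^+$. By (\ref{pm}),
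\[
h(G)\ge\ell^{n'}e^{-\eps n}\left(\frac d{e\ell}\right)^{n'(1-1/\ell)}e^{-O(n/L^5)}\ge\left(\frac de\right)^{n-O(n/L^6)}e^{-O(n/L^5)}\ge\left(\frac de\right)^ne^{-O(n/L^5)},
\]
where the last step uses $\log d\le L$. Since $L^5=\Theta((d-\lambda)^{1/100})$, Theorem \ref{main} follows. \qed

\section{Concluding remarks}\label{conc}

The gap in Theorem \ref{main} cannot be replaced by a small constant. Let $d$ be a large multiple of four. Take two copies of $K_{d+1}$, delete a matching of $d/4$ edges from each, and join a new vertex to the $d$ ends of the deleted edges. The graph is $d$-regular and has a cut vertex, so it is not Hamiltonian. By interlacing, $\lambda_2$ is at most the largest eigenvalue of one modified clique. This is the larger root of $x^2-(d-2)x-3d/2$, which is less than $d-1/3$. Since $\lambda_n\ge-2-\sqrt d$, we have an $(n,d,d-1/3)$-graph.

The natural final form of the theorem would be that (\ref{target}) holds, as $d\to\infty$, whenever $d-\lambda$ exceeds an absolute constant. For Hamiltonicity, M\"uyesser \cite{Mu} asks whether $d-\lambda\ge2$ is enough. Our method does not reach a constant gap. With such a gap, a boundedly small set of vertices may disconnect the graph, whereas we use a growing number of disjoint reservoirs, each connected and dominating.

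Finally, eigenvalues entered the proof only through (\ref{exp}). So (\ref{target}) holds, as $d\to\infty$, for all $d$-regular graphs whose bipartite double cover has edge isoperimetric number at least $(\log d)^{501}$. This addresses the suggestion in \cite{Kr} to count Hamilton cycles under less restrictive notions of pseudo-randomness.

\end{document}
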